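\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[left=2.8cm,right=2.8cm,top=2.9cm,bottom=2.9cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\diag}{diag}
\newcommand{\HH}{\mathcal H}
\newcommand{\NN}{\mathcal N}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\tn}[1]{[\![#1]\!]}

\title[Cubic NLS equation on the star graph]{Asymptotic stability and radiative instability for the cubic NLS equation on the star graph}
\author{Claude}
\date{Autonomous unpublished manuscript}

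\begin{document}

\begin{abstract}
We classify by stability the standing waves of the focusing cubic Schr\"odinger equation on a star graph, for almost every self-adjoint vertex coupling and all but countably many frequencies. Every local minimizer of the energy at fixed mass is asymptotically stable, and every other standing wave is orbitally unstable. We assume no smallness, no spectral condition and no Fermi Golden Rule.

We also treat the repulsive $\delta'_s$ coupling of intensity $\beta$. Its symmetric standing wave is spectrally stable at all large frequencies $\omega$. Nevertheless, all its positive standing waves are orbitally unstable whenever $\beta^2\omega$ is transcendental.

Both results follow from an arithmetic argument, based on the integrability of the equation on each edge, which shows that a Fermi Golden Rule holds at some finite order.
\end{abstract}

\maketitle

\section{Introduction}

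Let $\Gamma$ be the graph obtained by gluing $N\geq2$ half-lines at their origins. A function on $\Gamma$ is a vector $v=(v_j)_{j=1}^N$ of functions on $(0,\infty)$, and products are taken componentwise. We study the equation
\begin{equation}\label{NLS}
i\partial_tu=-\Delta_Bu-2|u|^2u,\qquad u(0)=u_0\in H^1(\Gamma),
\end{equation}
where $B$ is a Hermitian $N\times N$ matrix, $\Delta_Bv=v''$, and
\[
\dom(\Delta_B)=\{v\in H^2(\Gamma):\ v'(0)=Bv(0)\}.
\]
The factor $2$ is a normalization. The self-adjoint vertex conditions are $(U-\Id)v(0)+i(U+\Id)v'(0)=0$ with $U$ unitary. They take the above form unless $-1$ is an eigenvalue of $U$, so \eqref{NLS} covers a set of couplings of full Haar measure. The $\delta'_s$ coupling of intensity $\beta$ corresponds to $B_{jk}=1/\beta$ for all $j,k$.

Problem \eqref{NLS} is globally well-posed, by the same proof as for the $\delta'_s$ coupling \cite[Section 2]{Gol}. It conserves the energy and the mass
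\[
E(u)=\tfrac12\|u'\|_2^2+\tfrac12\langle Bu(0),u(0)\rangle-\tfrac12\|u\|_4^4,\qquad M(u)=\tfrac12\|u\|_2^2 .
\]
A standing wave is a nonzero solution $e^{i\omega t}\phi(x)$. The basic question is which standing waves are stable, and what happens to the solutions near them.

This question has been studied coupling by coupling: see \cite{ACFN,AG18} for the $\delta$ coupling and \cite{ABG,AN,AG20,Gol} for the $\delta'$ and $\delta'_s$ couplings. The usual tools are two. Nondegenerate local minimizers of $E$ at fixed mass are orbitally stable \cite{GSS}, and a mismatch between two Morse indices produces an unstable eigenvalue \cite{Gri}. Neither applies to a spectrally stable wave which is not a local minimizer. For the cubic $\delta'_s$ model with $\beta>0$, Goloshchapova \cite{Gol} proved that the symmetric profile $\phi_\beta$ is unstable for $\omega<2N^2/\beta^2$, extending \cite{AG20}. For larger $\omega$ her results concern symmetric perturbations only. We will see that at high frequency $\phi_\beta$ lies exactly in the gap between the two tools.

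Asymptotic stability on graphs was posed as an open problem in \cite{Noj}. Earlier results concern special nonlinearities \cite{LZ}, small solitons of a $\delta$ potential \cite{CM19,MMS}, or even solutions with a $\delta$ potential, for which the cubic problem is integrable \cite{DP}.

Both problems are governed by the internal modes of the linearization. A high enough harmonic of such a mode lies in the continuous spectrum and is expected to radiate \cite{Sig,BP,SW}. This damps modes of positive energy and amplifies modes of negative energy. Cuccagna \cite{Cuc} and Cuccagna and Maeda \cite{CM16} derived the instability of spectrally stable excited states in this way (see also \cite{KPS}). These arguments assume the \emph{Fermi Golden Rule}, which says that a certain radiation coefficient does not vanish. It has been checked in some models at second and third order \cite{Mar,CM24}. On the star graph, however, the order of the first radiating harmonic is unbounded.

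This paper has two principal results.

Firstly, Theorem \ref{generic} answers the question for almost every coupling. \emph{For almost every $B$ and all but countably many $\omega$, every standing wave of frequency $\omega$ is either a local minimizer, and then asymptotically stable, or orbitally unstable.} It suffices that the entries of $B/\sqrt\omega$ be algebraically independent.

Secondly, we treat the repulsive $\delta'_s$ coupling, which is far from generic. By Theorem \ref{deltaprime}, \emph{all its positive standing waves are orbitally unstable if $\beta^2\omega$ is transcendental, although $\phi_\beta$ is spectrally stable for $\omega\geq80N^2/\beta^2$.} For the cubic equation this settles the cases of the repulsive problem left open in \cite{AG20,Gol}, outside a countable set of frequencies.

We never compute a radiation coefficient. Suppose instead that all harmonics of a mode of frequency $\lambda$ fail to radiate. On each edge we then obtain a formal superposition of solitons with wave numbers $\sqrt{1\pm n\lambda}$. The vertex conditions force the wave numbers that occur to lie in one finitely generated field. If $\lambda$ is transcendental, only finitely many can do so. The solution is then a rational function of $e^{i\lambda t}$, up to a phase, and its limit in imaginary time is incompatible with the conservation of mass and the vertex conditions.

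This argument is the new ingredient. The passage from radiation to dynamics follows the scheme of Cuccagna and Maeda \cite{CM24}, which combines a refined profile, a smoothing estimate and the virial estimate of Kowalczyk, Martel and Mu\~noz \cite{KMM}. We adapt it to the case where the first nonzero coefficient has unknown order. The method is specific to the cubic equation, and it gives no information at the exceptional frequencies.

Section 2 describes the linearization. Section 3 derives stability and instability from radiation at a finite order. Section 4 analyzes the modes that do not radiate. The principal results are proved in Section 5.

\medskip
\textbf{Notation.} The spaces $L^q(\Gamma)$ and $H^k(\Gamma)$ are direct sums over the edges, $\|\cdot\|_q$ is the $L^q$-norm, and $\langle\cdot,\cdot\rangle$ is the complex inner product. We write $\mathbf v=(v,\bar v)$, $\sigma_3(f,g)=(f,-g)$ and $\mathbf 1=(1,\dots,1)$. The vectors $e_k$ form the standard basis, and $C^t$ is the transpose of $C$. Algebraic independence is over $\mathbb Q$.

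\section{Linearization}

Recall that $e^{i\omega t}\phi$ is \emph{orbitally stable} if solutions starting sufficiently close to $\phi$ in $H^1(\Gamma)$ stay, for all time, in any prescribed neighborhood of $\{e^{i\theta}\phi:\theta\in\mathbb R\}$. We call $\phi$ a \emph{local minimizer} if it minimizes $E$ among the $H^1$-close functions of the same mass.

\begin{definition}
A standing wave is asymptotically stable if it is orbitally stable and, for every $u_0$ close enough to $\phi$ in $H^1(\Gamma)$, there are a standing wave profile $\phi_+$ and phases $\theta(t)$ such that $e^{-i\theta(t)}u(t)\to\phi_+$ as $t\to+\infty$, uniformly on bounded subsets of $\Gamma$.
\end{definition}

A standing wave has $\omega>0$, and each component of $\phi$ is either zero or of the form $e^{i\theta_j}\sqrt\omega\sech(\sqrt\omega x+x_j)$. Until Section 5 we assume that no component is zero. After a scaling, which replaces $B$ by $B/\sqrt\omega$, and a conjugation of $B$ by $\diag(e^{i\theta_j})$, we have
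\[
\omega=1,\qquad\phi_j=\sech(x+x_j).
\]
Put
\[
T=\diag(\tanh x_j),\qquad Q=\diag(\sech x_j),\qquad C=Q(B+T)Q .
\]
Then $Q^2=1-T^2$, and the vertex condition for $\phi$ says that $C\mathbf 1=C^t\mathbf 1=0$.

For $u=e^{it}(\phi+v)$ the linearized equation is $\partial_t\mathbf v=i\HH\mathbf v$, where
\[
\HH=-\sigma_3L,\qquad
L=\begin{pmatrix}-\Delta_B+1-4\phi^2&-2\phi^2\\-2\phi^2&-\Delta_{B^t}+1-4\phi^2\end{pmatrix}.
\]
The operator $L$ represents the Hessian of the action $S=E+M$. We have $\HH^*=\sigma_3\HH\sigma_3$, and $\HH$ anticommutes with the conjugation $(f,g)\mapsto(\bar g,\bar f)$. Its essential spectrum is $\mathbb R\setminus(-1,1)$. The wave is \emph{spectrally stable} if the spectrum of $\HH$ is real.

Let $a^2=1+\lambda$ and $b^2=1-\lambda$. Differentiation shows that on the $j$th edge the equation $\HH\xi=\lambda\xi$ has the well-known solutions \cite{Kau}
\begin{equation}\label{Psi}
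\Psi_a=e^{-ax}\big((a+\tanh)^2,\,-\sech^2\big),\qquad
\tilde\Psi_b=e^{-bx}\big(-\sech^2,\,(b+\tanh)^2\big),
\end{equation}
where $\tanh$ and $\sech$ are evaluated at $x+x_j$. For $\xi_j=Q_j(c_j\Psi_a+d_j\tilde\Psi_b)$ the vertex conditions become $W\binom cd=0$, with
\[
W=\begin{pmatrix}Q^2(a+T)(Q^2-\lambda)&Q^4(b+T)\\Q^4(a+T)&Q^2(b+T)(Q^2+\lambda)\end{pmatrix}
-\begin{pmatrix}C(a+T)^2&-CQ^2\\-C^tQ^2&C^t(b+T)^2\end{pmatrix}.
\]
Set $D=\det W$ and $\rho=a+b$. Note that $\lambda^2=\rho^2(1-\rho^2/4)$.

\begin{lemma}\label{det}
$(i)$ Let $\re a,\re b>0$. Then the algebraic multiplicity of $\lambda$ as an eigenvalue of $\HH$ equals its order as a zero of $D$.

$(ii)$ If $\lambda>1$ is an eigenvalue, then $W\binom c0=0$ for some $c\neq0$. If $\HH\xi=\xi$ has a nonzero bounded solution satisfying the vertex conditions, then $D=0$ at $(a,b)=(\sqrt2,0)$.

$(iii)$ We have
\begin{equation}\label{D}
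D=D_*\det\big(\Id+\lambda^{-2}\mathsf N\,(C\oplus C^t)\big),\qquad D_*=\prod_{j=1}^N\big(-\lambda^2Q_j^4(a+T_j)(b+T_j)\big),
\end{equation}
where
\[
\mathsf N=\begin{pmatrix}k(a,b)&-\rho\\-\rho&k(b,a)\end{pmatrix},\qquad k(a,b)=\frac{(a+T)^2(a-T)}{Q^2}+\frac{Q^2}{b+T}.
\]
Moreover, $D$ is a polynomial in $\rho$, $T$ and $C$ with rational coefficients.
\end{lemma}

\begin{proof}
$(i)$ Without vertex conditions, $\HH-\lambda$ maps $H^2$ onto $L^2$, and \eqref{Psi} gives an analytic basis of its kernel. With vertex conditions, it is therefore locally analytically equivalent to $W\oplus\Id$.

$(ii)$ For $\lambda>1$ the $L^2$-solutions on an edge are the multiples of $\Psi_a$. For $\lambda=1$ the bounded solutions are spanned by $\Psi_{\sqrt2}$ and $\tilde\Psi_0$.

$(iii)$ Factoring out the first matrix in $W$ gives \eqref{D}. Since $\mathsf N$ is symmetric, transposition shows that $D$ is symmetric in $a,b$. It remains to use $ab=\rho^2/2-1$.
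\end{proof}

\begin{definition}
We call $\phi$ nonresonant if the following conditions hold.

$(N1)$ The eigenvalue $0$ of $\HH$ has algebraic multiplicity two.

$(N2)$ There is no eigenvalue $\lambda>1$, and $\HH\xi=\xi$ has no nonzero bounded solution satisfying the vertex conditions.

$(N3)$ The eigenvalues $\lambda_1,\dots,\lambda_m$ in $(0,1)$ are algebraically simple, and $1,\lambda_1,\dots,\lambda_m$ are linearly independent over $\mathbb Q$.
\end{definition}

Nonreal eigenvalues are allowed. An eigenpair $(\lambda,\xi)$ with $0<\lambda<1$ is an \emph{internal mode}, and $\langle L\xi,\xi\rangle$ is its \emph{energy}.

To describe the harmonics of a mode, put $s=it$ and regard $q=u$ and $r=\bar u$ as independent. Then \eqref{NLS} becomes
\begin{equation}\label{qr}
q_s=q''+2q^2r,\quad -r_s=r''+2r^2q,\qquad q'(0)=Bq(0),\quad r'(0)=B^tr(0).
\end{equation}

\begin{definition}
An internal mode $(\lambda,\xi)$ is radiating if \eqref{qr} has no formal solution
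\begin{equation}\label{series}
q=e^s\sum_{n\geq0}q^{(n)}(x)\zeta^n,\qquad r=e^{-s}\sum_{n\geq0}r^{(n)}(x)\zeta^n,\qquad\zeta=e^{\lambda s},
\end{equation}
with exponentially decaying coefficients, $q^{(0)}=r^{(0)}=\phi$ and $(q^{(1)},r^{(1)})=\xi$.
\end{definition}

At order $n$ one has to invert $\HH-n\lambda$. If $\phi$ is nonresonant, this operator is injective for $n\geq2$. Thus a mode is radiating exactly when the recursion stops at a finite order. The usual Fermi Golden Rule would require it to stop at the first $n$ with $n\lambda>1$.

\section{Dynamics in the presence of radiating modes}

The aim of this section is the following criterion.

\begin{theorem}\label{criterion}
Let $\phi$ be nonresonant.

$(i)$ If $\phi$ is not a local minimizer, and every internal mode is radiating or has positive energy, then $e^{it}\phi$ is orbitally unstable.

$(ii)$ If $\phi$ is a local minimizer and every internal mode is radiating, then $e^{it}\phi$ is asymptotically stable.
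\end{theorem}

We first draw a consequence of $(N1)$. Let $v$ be in the kernel of the Hessian of $S$ restricted to $\{\re\langle v,\phi\rangle=0\}$. Then $\mathbf v$ belongs to the generalized kernel of $\HH$ and is symplectically orthogonal to $i\phi$. This generalized kernel is a symplectic plane, so $v\in\mathbb Ri\phi$. By the Implicit Function Theorem there is a smooth branch of profiles $\phi_\mu$, with frequencies $\omega_\mu$, such that $\phi_0=\phi$ and $M(\phi_\mu)=M(\phi)+\mu$. Let $\HH_\mu$ be the corresponding linearization, and let $\lambda(\mu)=(\lambda_k(\mu))_{k=1}^m$ be the continuations of the $\lambda_k$. They are real, being simple.

Let $P$ be the Riesz projection of $\HH$ for the eigenvalues $0,\pm\lambda_1,\dots,\pm\lambda_m$. Fix an integer $n_*\geq2$ larger than the orders at which the recursions of the radiating modes stop. Fix $\eta>0$ small in terms of $n_*$, and put
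\[
L^2_\eta=e^{-\eta x}L^2(\Gamma),\qquad\|w\|_\loc=\|e^{-\eta x/2}w\|_2 .
\]

\begin{lemma}\label{resolvent}
Uniformly in $\tau\in\mathbb R$ and in compactly supported $y\in\dom(\HH)$,
\[
\|y\|_\loc\lesssim\|(\HH-\tau)y\|_1+\|Py\|_2 .
\]
\end{lemma}

\begin{proof}
Each of the two components $f$ of $y$ solves $f''-\kappa^2f=F$, where $\kappa^2=1\pm\tau$, $\re\kappa\geq0$ and $|F|\lesssim|(\HH-\tau)y|+e^{-2x}|y|$. Integration from infinity gives
\begin{equation}\label{volterra}
|f'(x)+\kappa f(x)|\leq\|F\|_{L^1(x,\infty)} .
\end{equation}
For imaginary $\kappa$ this also holds with $-\kappa$. For large real $\kappa$ it bounds $(B+\kappa)f(0)$ or $(B^t+\kappa)f(0)$, and we integrate forward from $0$. In both cases $\|f\|_\infty\lesssim|\kappa|^{-1}\|F\|_1$. This proves the estimate for large $|\tau|$.

If the estimate fails, there are $\tau_l\to\tau$ and $y_l$ with $\|y_l\|_\loc=1$ for which the right-hand side tends to zero. By \eqref{volterra}, $|y_l|+|y_l'|\lesssim1+x$. A subsequence converges in $\|\cdot\|_\loc$ and locally in $C^1$ to a nonzero solution of $\HH y=\tau y$ that satisfies the vertex conditions and $Py=0$. In the limit the right-hand side of \eqref{volterra} is $O(e^{-x})$. Hence a component of $y$ decays exponentially if $\kappa\neq0$ and is bounded if $\kappa=0$. By $(N2)$, $\tau$ is an eigenvalue in $(-1,1)$. Then $y=Py=0$, a contradiction.
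\end{proof}

We now construct a refined profile. We use polynomials in $(z,\bar z)$, $z\in\mathbb C^m$, with coefficients smooth in $\mu$. Such a polynomial has \emph{type} $n\in\mathbb Z^m$ if its monomials $z^l\bar z^{l'}$ satisfy $l-l'=n$. Let $\mathcal R$ be the finite set of $n$ with $\sum|n_k|<n_*$ and $|n\cdot\lambda(0)|>1$.

For $n\in\mathcal R$, choose a basis $(\psi_{n,i})$ of the bounded solutions of $\HH\psi=n\cdot\lambda(0)\psi$ satisfying the vertex conditions. By $(N3)$ the numbers $n\cdot\lambda(0)$ are distinct, so all the $\psi_{n,i}$ are linearly independent on $0<x<1$. Hence there are smooth $G_{n,i}$, supported there, which are biorthogonal to the $\sigma_3\psi_{n,i}$. We suppress the index $i$.

\begin{lemma}\label{profile}
There exist polynomials $\Phi=\phi_\mu+O(|z|)$, with coefficients in $\dom(\Delta_B)\cap e^{-\eta x}H^2$, and $\Omega,Z_0,Z_k,\gamma_n$, such that
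\begin{equation}\label{Phi}
i(\Delta_B\Phi+2|\Phi|^2\Phi)=i\Omega\Phi+\mathcal D\Phi+R,\qquad
\mathbf R=\sum_{n\in\mathcal R}\gamma_nG_n+O_{L^2_\eta}(|z|^{n_*}),
\end{equation}
where $\mathcal D=Z_0\partial_\mu+\sum_k(Z_k\partial_{z_k}+\bar Z_k\partial_{\bar z_k})$. They have the following properties.

$(i)$ The coefficient of $z_k$ in $(\Phi,\bar\Phi)$ is an eigenfunction of $\HH_\mu$ for $\lambda_k(\mu)$.

$(ii)$ $\Omega-\omega_\mu$ and $Z_0$ are real, of type $0$ and $O(|z|^2)$. Further, $Z_k=i\lambda_k(\mu)z_k+O(|z|^3)$ has type $e_k$, and $\gamma_n=O(|z|^2)$ has type $n$.

$(iii)$ If the $k$th mode is radiating, there is $n_k<n_*$ such that, with $\gamma=(\gamma_n)_{n\in\mathcal R}$,
\begin{equation}\label{FGR}
|z_k|^{n_k}\lesssim|\gamma|+|z|^{n_k+1}\quad\text{for small }(\mu,z).
\end{equation}
\end{lemma}

\begin{proof}
We proceed by induction on the degree. For a monomial of type $n$, the coefficient $\xi$ of $(\Phi,\bar\Phi)$ must solve
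\[
i(\HH_\mu-n\cdot\lambda(\mu))\xi-X=F,
\]
where $F\in L^2_\eta$ is already known. The term $X$ collects the new coefficients of $\Omega,Z_0,Z_k,\gamma_n$. It ranges over the generalized kernel if $n=0$, over the eigenspace of $\pm\lambda_k$ if $n=\pm e_k$, and over the span of the $G_{n,i}$ if $n\in\mathcal R$. Otherwise $X=0$.

At $\mu=0$ the left-hand side is onto $L^2_\eta$. For $n\notin\mathcal R$ this follows from $(N1)$ and $(N3)$. For $n\in\mathcal R$, the operator $\HH-n\cdot\lambda(0)$ is Fredholm on $L^2_\eta$, since no characteristic exponent at infinity has real part $-\eta$. Its range is the annihilator of the $\sigma_3\psi_{n,i}$, which the $G_{n,i}$ complement. Thus there is a right inverse, smooth in small $\mu$. We make all choices compatible with the conjugation, and obtain \eqref{Phi}, $(i)$ and $(ii)$.

Now set $\mu=0$ and keep only the powers $z_k^l$ in \eqref{Phi} and its conjugate. If their coefficients in $\gamma$ all vanished, we would obtain the series \eqref{series} up to order $n_*-1$, with $\zeta=z_k$. For a radiating mode this contradicts the choice of $n_*$. So some $\gamma_{n_ke_k}$ contains $z_k^{n_k}$ with a nonzero coefficient. All other monomials of this type have higher degree, and \eqref{FGR} follows.
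\end{proof}

Suppose that $u(t)$ stays within $H^1$-distance $\delta$ of the orbit of $\phi$ for all $t\geq0$. The tangent vectors to $(\theta,\mu,z)\mapsto e^{i\theta}\Phi$ at the origin span $\ran P$. So for small $\delta$ there are $C^1$ parameters such that
\[
u=e^{i\theta}\big(\Phi(\mu,z)+w\big),\qquad P\mathbf w=0,\qquad|\mu|+|z|+\|w\|_{H^1}\lesssim\delta .
\]
For $t_1>0$ let $\tn{\cdot}$ denote the norm of $L^2(0,t_1)$.

\begin{proposition}\label{estimate}
If $\delta$ is small enough, then, uniformly in $t_1$,
\[
\tn{\,\|w\|_\loc}+\tn{\gamma}\lesssim1+\mathcal Z,\qquad\text{where }\mathcal Z=\tn{\,|z|^{n_*}} .
\]
\end{proposition}

\begin{proof}
We choose first a large $A$ and then $\delta\leq A^{-2}$ small. In this proof implicit constants do not depend on $A,\delta,t_1$, while $K_A$ denotes constants that may depend on $A$.

\textit{Step 1.} Let $\mathsf m=(\dot\theta-\Omega,\dot\mu-Z_0,(\dot z_k-Z_k)_k)$. By \eqref{Phi},
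\begin{equation}\label{w}
\partial_tw=i\Delta_Bw-i\dot\theta w+2i|w|^2w+h,
\end{equation}
where
\[
h=2i\big(|\Phi+w|^2(\Phi+w)-|\Phi|^2\Phi-|w|^2w\big)+R-i(\dot\theta-\Omega)\Phi-(\partial_t-\mathcal D)\Phi .
\]
We apply $P$ to the equation for $\mathbf w$ and use $P\HH\mathbf w=0$. The resulting linear system for $\mathsf m$ is invertible, and we get
\begin{equation}\label{mod}
|\mathsf m|\lesssim\delta\|w\|_\loc+|\gamma|+|z|^{n_*},\qquad\|e^{\eta x/2}h\|_2\lesssim\|w\|_\loc+|\gamma|+|z|^{n_*}.
\end{equation}
In particular, $|\dot\theta-1|\lesssim\delta$.

\textit{Step 2.} We prove a virial estimate. Let $\chi_0$ be smooth and nondecreasing, equal to $0$ near $0$ and to $1$ on $[1,\infty)$. Put $\chi=\chi_0e^{-x/A}$, $\varphi=\int_0^x\chi^2$ and $v=\chi w$. Since $\varphi$ vanishes near the vertex, the usual computation, justified by mollification, has no boundary terms:
\begin{align*}
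\frac d{dt}\im\int_\Gamma\varphi\bar ww'={}&2\|v'\|_2^2+\int_\Gamma(\chi\chi''-\chi'^2)|w|^2-\int_\Gamma\chi^2|w|^4\\
&+\im\int_\Gamma\bar h(2\varphi w'+\varphi'w).
\end{align*}
The function $\chi\chi''-\chi'^2$ is bounded and vanishes for $x\geq1$. The last term is $O\big(\|e^{\eta x/2}h\|_2(\|v'\|_2+\|w\|_\loc)\big)$. For $Y=\int_{x>1}\chi^2|w|^4=\int_{x>1}e^{2x/A}|v|^4$, integration by parts gives $Y\leq2A\|w\|_\infty Y^{1/2}\|v'\|_2$. Hence $Y\lesssim A^2\delta^2\|v'\|_2^2$. Integrating in time, we obtain
\begin{equation}\label{virial}
\tn{\,\|v'\|_2}\lesssim K_A+\tn{\,\|w\|_\loc}+\tn\gamma+\mathcal Z .
\end{equation}

\textit{Step 3.} Put $\NN=\|v'\|_2+\|w\|_\loc+|\gamma|$. From $|v(x)|\leq\sqrt x\|v'\|_2$ we get
\begin{equation}\label{hardy}
\|w\|_{L^2(x<2A)}\lesssim A\NN,\qquad\|w'\|_{L^2(A<x<2A)}\lesssim\NN,\qquad\|1_{x>A}w\|_\loc\lesssim A^{-1/2}\NN .
\end{equation}
Let $y=(1-\chi_0(x/A-1))\mathbf w$, where $\chi_0=0$ on the negative axis. Define
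\[
\|F\|_*=\big\|(e^{-\eta x/2}+A^{-1/2}1_{x<2A})^{-1}F\big\|_2 .
\]
This is a Hilbert norm, and $\|F\|_1\lesssim\|F\|_*$. Equation \eqref{w} gives
\begin{equation}\label{y}
\partial_ty=i\HH y+\sum_n\gamma_nG_n+h_1+h_2,
\end{equation}
where
\[
h_1\in\ran P,\qquad\|h_1\|_*\lesssim|\mathsf m|,\qquad\|h_2\|_*\lesssim A^{-1/2}\NN+|z|^{n_*}.
\]
Here $h_1$ consists of the last two terms of $h$, with the derivatives of $e^{i\theta}\Phi$ evaluated at the origin. The term $h_2$ contains the commutator with the cutoff and terms that are pointwise $O(\delta|w|1_{x<2A})$, both controlled by \eqref{hardy}. Its remaining terms have norm $O((\delta+e^{-\eta A/2})|\mathsf m|+|z|^{n_*})$.

Multiply $y$ by a time cutoff supported in $[0,t_1+1]$ and equal to $1$ on $[1,t_1]$. Take the Fourier transform in time, and apply Lemma \ref{resolvent} and the Plancherel theorem. Since $Py=P(y-\mathbf w)$, the last estimate in \eqref{hardy} yields
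\begin{equation}\label{smooth}
\tn{\,\|w\|_\loc}\lesssim K_A+\tn\gamma+A^{-1/2}\tn\NN+\mathcal Z .
\end{equation}

\textit{Step 4.} Fix $n\in\mathcal R$. We show that $\gamma_n$ oscillates with frequency close to $n\cdot\lambda(\mu)$. Put
\[
\nabla=\frac d{dt}-in\cdot\lambda(\mu(t)),\qquad\gamma^{(l)}=(\mathcal D-in\cdot\lambda(\mu))^l\gamma_n .
\]
By Lemma \ref{profile}-$(ii)$, $\gamma^{(l)}$ has type $n$ and is $O(|z|^{2+2l})$. Moreover, $\nabla\gamma^{(l)}=\gamma^{(l+1)}+O(\delta|\mathsf m|)$. Let $g_l=\tn{\gamma^{(l)}}$ and $\mathcal E=1+\delta\tn\NN+\mathcal Z$. As $\nabla$ is skew-symmetric, integration by parts gives
\[
g_l^2\lesssim1+g_{l-1}g_{l+1}+\mathcal E(g_{l-1}+g_l),\qquad l\geq1 .
\]
Also $g_{n_*}\lesssim\mathcal E$. By downward induction on $l$, for every $\epsilon>0$ there is a constant $K(\epsilon)$ with $g_l\leq\epsilon g_{l-1}+K(\epsilon)\mathcal E$. In particular,
\begin{equation}\label{interp}
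\tn{\nabla\gamma_n}\leq A^{-2}\tn{\gamma_n}+K_A\mathcal E .
\end{equation}

\textit{Step 5.} Let $y_n=\langle y,\sigma_3\psi_n\rangle$, so that $|y_n|\lesssim A^{3/2}\NN$. The function $\sigma_3\psi_n$ is bounded and annihilates $\ran P$. Hence \eqref{y} and $|\mu|\lesssim A^{-2}$ give
\[
\nabla y_n=\gamma_n+O(A^{-1/2}\NN+|z|^{n_*}).
\]
We multiply by $\bar\gamma_n$ and integrate by parts:
\[
\tn{\gamma_n}^2\lesssim K_A+A^{3/2}\tn\NN\,\tn{\nabla\gamma_n}+\tn{\gamma_n}\big(A^{-1/2}\tn\NN+\mathcal Z\big).
\]
By \eqref{interp}, for $\delta$ small in terms of $A$, this implies $\tn\gamma\lesssim A^{-1/4}\tn\NN+K_A(1+\mathcal Z)$. By \eqref{virial} and \eqref{smooth}, the same bound holds for $\tn\NN$. A large $A$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{criterion}]
\textit{Step 1.} Let $u$ be as above, and let $z'$ collect the coordinates of the radiating modes. Suppose that
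\begin{equation}\label{cone}
|z|\lesssim|z'|+\|w\|_\loc\quad\text{for all }t\geq0,
\end{equation}
with a constant independent of $\delta$. If $|z'|\leq\|w\|_\loc$, then $|z|^{n_*}\lesssim\delta\|w\|_\loc$. Otherwise \eqref{FGR}, applied to the largest coordinate of $z'$, gives $|z|^{n_*}\lesssim\delta|\gamma|$. So $\mathcal Z$ can be absorbed in Proposition \ref{estimate}, and
\begin{equation}\label{L2}
\|w\|_\loc,\ |\gamma|,\ |z|^{n_*}\in L^2(0,\infty).
\end{equation}
The functions $z$ and $\|w\|_\loc^2$ have bounded derivatives. Therefore they tend to $0$.

\textit{Step 2.} We prove $(i)$. Assume that $\phi$ is orbitally stable. Then we can find such a $u$ with $M(u)=M(\phi)$ and $S(u)<S(\phi)$. Let $v=e^{-i\theta}u-\phi$. The vector $(\phi,\phi)\in\ker\HH^*$ is orthogonal to $\mathbf w$ and to the internal modes, so the equality of masses gives $|\mu|\lesssim\|v\|_{H^1}^2$. The eigenspaces of the $\pm\lambda_k$ and $\ker P$ are mutually $L$-orthogonal. Hence, with $\epsilon_k$ the energies of the modes,
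\[
0>2\big(S(u)-S(\phi)\big)=\sum_k\epsilon_k|z_k|^2+\tfrac12\langle L\mathbf w,\mathbf w\rangle+O(\|v\|_{H^1}^3).
\]
By the trace inequality, $\langle L\mathbf w,\mathbf w\rangle\geq\|w\|_{H^1}^2-O(\|w\|_\loc^2)$. The non-radiating modes have $\epsilon_k>0$. It follows that $\|v\|_{H^1}\lesssim|z'|+\|w\|_\loc$, which implies \eqref{cone}. By Step 1, $v\to0$ in $H^1$. Then $S(u)=S(\phi)$, a contradiction.

\textit{Step 3.} We prove $(ii)$. The constrained Hessian is nonnegative with kernel $\mathbb Ri\phi$, so it is coercive modulo this kernel. Thus $\phi$ is orbitally stable \cite{GSS}. Since $z'=z$, Step 1 applies to all nearby solutions. As $w$ is bounded in $H^1$, it tends to $0$ uniformly on bounded sets. By \eqref{w}, \eqref{mod} and \eqref{L2}, the derivative of $M(w)$ is integrable. Hence $M(\phi)+\mu=M(u)-M(w)+o(1)$ converges, and so does $\phi_\mu$.
\end{proof}

\begin{remark}\label{sector}
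Suppose that $B$ and $\phi$ are invariant under a group of permutations of the edges. Then the definitions and proofs above apply without change in the space of invariant functions.
\end{remark}

\section{Identification of the non-radiating modes}

Throughout this section, $(\lambda,\xi)$ is an internal mode which is not radiating, $\lambda$ is transcendental, and $(q,r)$ is a formal solution \eqref{series}. Put
\[
a_i=\sqrt{1+i\lambda}\quad(i=0,1,2,\dots),\qquad b_l=\sqrt{1-l\lambda}\quad(0\leq l<1/\lambda).
\]
Here $i$ and $l$ are integer indices. Given numbers $c_i,d_l$, let $\mathsf e_i=c_ie^{a_i^2s-a_ix}$ and $\mathsf f_l=d_le^{-b_l^2s-b_lx}$. Define
\begin{equation}\label{tau}
\tau_k=\sum_{|I|-|J|=k}\frac{V(a_I)^2\,V(b_J)^2}{\prod_{i\in I,\,l\in J}(a_i+b_l)^2}\prod_{i\in I}\mathsf e_i\prod_{l\in J}\mathsf f_l,
\end{equation}
where $I,J$ are finite sets of indices and $V$ is the Vandermonde determinant. Hirota's multi-soliton formula \cite{Hir} states that
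\begin{equation}\label{hirota}
q=\tau_1/\tau_0,\qquad r=\tau_{-1}/\tau_0
\end{equation}
solve the differential equations in \eqref{qr}, and that $qr=(\log\tau_0)''$. These are algebraic identities in the amplitudes and wave numbers, so no reality condition is needed. They hold for our formal series, since each power of $\zeta$ involves finitely many terms.

\begin{lemma}\label{rep}
On the $j$th edge, $(q_j,r_j)$ has the form \eqref{hirota} for some numbers $c_{i,j},d_{l,j}$, with $c_{0,j}=d_{0,j}=2e^{-x_j}$.
\end{lemma}

\begin{proof}
At order zero, \eqref{hirota} gives $\phi_j$. At order $n\geq1$ it gives
\begin{equation}\label{order}
\frac{c_n}{(a_n+1)^2}\Psi_{a_n}+\frac{d_n}{(b_n+1)^2}\tilde\Psi_{b_n}+\text{terms involving only indices below }n,
\end{equation}
where the second term is absent if $n\lambda>1$. Suppose that the two series agree below order $n$. Their difference at order $n$ is a decaying solution of $\HH\xi=n\lambda\xi$ on the edge. By \eqref{Psi}, a choice of $c_n,d_n$ removes it.
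\end{proof}

For $n\lambda>1$ there are $N$ unknowns $c_{n,j}$ and $2N$ vertex conditions. The next proposition exploits this. Put
\[
\Pi(\nu)=C+C^t-2CTQ^{-4}C^t+\nu\,(CQ^{-2}-Q^{-2}C^t).
\]

\begin{proposition}\label{finite}
Only finitely many $c_{n,j}$ are nonzero in each of the following cases.

$(a)$ The polynomial $\det\Pi(\nu)$ is not identically zero.

$(b)$ The coupling is $\delta'_s$, the components $(q_j,r_j)$ with $j\geq2$ coincide, and $r_1^2\neq r_2^2$ as formal series at $x=0$.
\end{proposition}

\begin{proof}
\textit{Step 1.} It suffices to find a finitely generated field $\mathbb K\supset\mathbb Q(\lambda)$ that contains $a_n$ whenever some $c_{n,j}\neq0$. Indeed, the algebraic closure of $\mathbb Q(\lambda)$ in $\mathbb K$ is a finite extension, so it has finitely many intermediate fields. But the elements $1+n\lambda$, $n\geq1$, are non-associate primes of $\mathbb Q[\lambda]$. Hence the quadratic extensions $\mathbb Q(\lambda,a_n)$ are pairwise distinct.

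\textit{Step 2.} Consider case $(a)$. Let $\mathbb K_n$ be generated by $\lambda$, the entries of $B$, all $b_l$ and $d_{l,j}$, and the pairs $a_i,c_{i,j}$ with $i\leq n$ and $c_{i,j}\neq0$. For $\nu=n\lambda>1$ put
\[
X=\Big(\frac{c_{n,j}}{Q_j(a_n+1)^2}\Big)_{j=1}^N,\qquad Y=(a_n+T)X .
\]
By \eqref{order}, the vertex conditions at order $n$ imply that $W\binom X0$, evaluated at the frequency $\nu$, has entries in $\mathbb K_{n-1}$. Since $(a_n+T)^2X=2TY+(Q^2+\nu)X$, we have
\[
W\binom X0=\begin{pmatrix}-C(Q^2+\nu)&Q^2(Q^2-\nu)-2CT\\C^tQ^2&Q^4\end{pmatrix}\binom XY .
\]
The last matrix has entries in $\mathbb K_{n-1}$, and the Schur complement of its block $Q^4$ is $-\Pi(\nu)Q^2$. So it is invertible for all large $n$, and then $X,Y\in\mathbb K_{n-1}^N$. If $X_j\neq0$, it follows that $a_n=Y_j/X_j-T_j\in\mathbb K_{n-1}$. Thus the fields $\mathbb K_n$ stabilize, and Step 1 applies.

\textit{Step 3.} We turn to case $(b)$. On each edge put
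\[
H=\sum_ih_ie^{a_i^2s-a_ix},\qquad h_i=c_i\prod_l(a_i+b_l)^{-2},\qquad H_k=(-\partial_x)^kH .
\]
Then $\partial_sH_k=H_{k+2}$. There are finitely many sets $J$ in \eqref{tau}, and the coefficient of $\prod_{i\in I}h_i$ is a symmetric polynomial in $a_I$ which vanishes when two arguments coincide. Therefore $\tau_0,\tau_{\pm1}$ are polynomials in the $\mathsf f_l$ and finitely many $H_k$, and $q,r$ are rational functions of them. Define polynomials in a new variable $a$ by
\[
p_1=\sum_k\frac{\partial q}{\partial H_k}a^k,\qquad p_2=\sum_k\frac{\partial r}{\partial H_k}a^k .
\]
Adding $\epsilon e^{a^2s-ax}$ to $H$ changes $(q,r)$ by $\epsilon(p_1,p_2)e^{a^2s-ax}+O(\epsilon^2)$. Let $\ell$ be twice the number of the $b_l$. By \eqref{tau}, the corresponding variation of $\tau_k$ has degree at most $\ell+2k-2$ in $a$, and the coefficient of this power is $\tau_{k-1}$. Hence $p_1$ is monic of degree $\ell$, and $\deg p_2\leq\ell-2$. The variation solves the linearized equations, the second of which reads
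\[
2a(p_2'-ap_2)-2r^2p_1=\partial_sp_2+p_2''+4qrp_2 .
\]
The right-hand side has degree at most $\ell-2$, and $\deg p_1'\leq\ell-1$. Consequently,
\begin{equation}\label{symbols}
\deg(a^2p_2+r^2p_1)\leq\ell-1,\qquad\deg\big(a^2(p_2'-ap_2)+r^2(p_1'-ap_1)\big)\leq\ell-1 .
\end{equation}

\textit{Step 4.} From now on all series are evaluated at $x=0$. Let $\mathbb F$ be the field generated over $\mathbb F_0=\mathbb C(e^s,\zeta)$ by the series $H_{k,j}$, where $k\geq0$ and $j=1,2$ labels the edge. We claim that $\mathbb F$ has finite transcendence degree. This degree is the dimension of the space of K\"ahler differentials of $\mathbb F$ over $\mathbb F_0$. The derivation $\partial_s$ acts on this space by $\partial_s(f\,dg)=(\partial_sf)\,dg+f\,d(\partial_sg)$.

Let $\mathcal V_k$ be the span of the $dH_{i,j}$ with $i\leq k$. The differentials $dq,dr,dq',dr'$ are obtained from $p_1,p_2,p_1'-ap_1,p_2'-ap_2$ by replacing $a^k$ with $dH_k$. So \eqref{symbols} gives
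\begin{equation}\label{diff}
\partial_s\,dr_j\equiv-r_j^2\,dq_j,\qquad\partial_s\,dr_j'\equiv-r_j^2\,dq_j'\pmod{\mathcal V_{\ell-1}}.
\end{equation}
For the vectors $q=(q_1,q_2)$ and $r=(r_1,r_2)$ the vertex conditions are
\[
q'=B_2q,\qquad r'=B_2r,\qquad B_2=\frac1\beta\begin{pmatrix}1&N-1\\1&N-1\end{pmatrix}.
\]
As $p_1$ is monic, the first one shows that $\mathcal V_{\ell+1}=\mathcal V_\ell$. Both together with \eqref{diff} give
\[
\big(B_2\diag(r_j^2)-\diag(r_j^2)B_2\big)\,dq\equiv0\pmod{\mathcal V_{\ell-1}}.
\]
This matrix has zero diagonal, and its other entries are nonzero multiples of $r_1^2-r_2^2$. It is therefore invertible, and $\mathcal V_\ell=\mathcal V_{\ell-1}$. Now $\partial_s\mathcal V_{\ell-1}\subset\mathcal V_{\ell+1}=\mathcal V_{\ell-1}$, so $\mathcal V_{\ell-1}$ contains every $dH_{k,j}$. The claim follows.

\textit{Step 5.} By Step 4, each of the power series $\sum_nh_{n,j}\zeta^n$ and $\sum_na_nh_{n,j}\zeta^n$ satisfies an algebraic differential equation. The coefficients of any such series $f=\sum f_n\zeta^n$ lie in a finitely generated field. We recall the argument, which goes back to Hurwitz \cite{Hur}.

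Take an equation $U(\zeta,f,\vartheta f,\dots,\vartheta^kf)=0$, $\vartheta=\zeta\partial_\zeta$, of least degree in the last $k+1$ variables. The partial derivatives of $U$ in these variables do not all vanish on $f$. Let $n_0$ be their least order in $\zeta$. For $n>n_0$, the coefficient of $\zeta^{n+n_0}$ in the equation expresses $\pi(n)f_n$ as a polynomial in $f_0,\dots,f_{n-1}$ and the coefficients of $U$. Here $\pi$ is a fixed nonzero polynomial, so large $n$ add no new generators.

Thus all $h_{n,j}$ and $a_nh_{n,j}$ lie in one finitely generated field, and Step 1 applies.
\end{proof}

When Proposition \ref{finite} applies, $e^{-s}q$ and $e^sr$ are rational in $\zeta$, and we may let $s\to+\infty$. The mass on the $j$th edge is
\[
m_j=\int_0^\infty q_jr_j\,dx=-\frac{\tau_0'}{\tau_0}\Big|_{x=0},
\]
where the integral is taken coefficientwise. By \eqref{qr}, $\partial_s(qr)=(q'r-qr')'$ and $\sum_j(q_j'r_j-q_jr_j')=0$ at the vertex. So the rational function $\sum_jm_j$ is constant. Comparing $\zeta=\infty$ with $\zeta=0$, we get
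\begin{equation}\label{mass}
\sum_{j=1}^Nm_j(\infty)=\sum_{j=1}^N(1-T_j).
\end{equation}

\begin{lemma}\label{infinity}
Suppose that $I=\{i:c_{i,j}\neq0\}$ is finite, and let $J=\{l:d_{l,j}\neq0\}$. The following assertions hold at $x=0$ as $s\to+\infty$.

$(i)$ Let $|I|\neq|J|$. Let $I',J'$ consist of the $\min(|I|,|J|)$ largest elements of $I,J$. Then $q_j'r_j'\to0$ and $m_j(\infty)=\sum_{I'}a_i+\sum_{J'}b_l$.

$(ii)$ Let $|I|=|J|$, $I'=I\setminus\{0\}$ and $J'=J\setminus\{0\}$. Define $\hat T_j\in(-1,1)$ by
\[
\frac{1-\hat T_j}{1+\hat T_j}=\kappa_j\frac{1-T_j}{1+T_j},\qquad\kappa_j=\prod_{i\in I'}\Big(\frac{a_i-1}{a_i+1}\Big)^2\prod_{l\in J'}\Big(\frac{1-b_l}{1+b_l}\Big)^2 .
\]
Then $q_j'/q_j\to-\hat T_j$, $q_j'r_j'\to\hat T_j^2(1-\hat T_j^2)$ and $m_j(\infty)=\sum_{I'}a_i+\sum_{J'}b_l+1-\hat T_j$.
\end{lemma}

\begin{proof}
Each term of $e^{-ks}\tau_k$ is a monomial in $\zeta$ whose degree is the sum of its indices. Recall that $0\in I\cap J$.

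$(i)$ Let $|I|>|J|=n$, the other case being symmetric. Write $I=\{i_1>i_2>\dots\}$. The unique term of highest degree in $\tau_0$ is indexed by $(I',J')$, which gives $m_j(\infty)$. The degree of $\tau_1$ exceeds that of $\tau_0$ by at most $i_{n+1}$. The degree of $\tau_{-1}$ is smaller by at least $i_n$. Hence $q_j'r_j'=O(\zeta^{i_{n+1}-i_n})\to0$.

$(ii)$ The leading terms of $\tau_0$ are indexed by $(I,J)$ and $(I',J')$, and their ratio is $\kappa_je^{-2(x+x_j)}$. The leading terms of $\tau_1$ and $\tau_{-1}$ are indexed by $(I,J')$ and $(I',J)$. So $e^{-s}q_j$ and $e^sr_j$ tend to nonzero multiples of $\sech(x+\hat x_j)$, where $\tanh\hat x_j=\hat T_j$. Moreover, $q_jr_j=(\log\tau_0)''\to\sech^2(x+\hat x_j)$. The three limits follow.
\end{proof}

\section{Orbital instability and asymptotic stability}

\subsection{Stability analysis for generic couplings}

Our first principal result is the following.

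\begin{theorem}\label{generic}
Let $N\geq2$ and $\omega>0$, and suppose that the $N^2$ entries of $B/\sqrt\omega$ are algebraically independent. Let $e^{i\omega t}\phi$ be any standing wave of \eqref{NLS}.

$(i)$ If $\phi$ is a local minimizer, then $e^{i\omega t}\phi$ is asymptotically stable.

$(ii)$ Otherwise $e^{i\omega t}\phi$ is orbitally unstable.

\noindent For almost every Hermitian $B$, the hypothesis holds for all but countably many $\omega$.
\end{theorem}

\begin{proof}
Almost every $B$ has algebraically independent entries. For such $B$ and any nonzero rational polynomial $U$, the expression $U(B/\sqrt\omega)$ is a nonzero polynomial in $\omega^{-1/2}$. This proves the last assertion.

Now scale to $\omega=1$. By Theorem \ref{criterion}, it suffices to show that $\phi$ has no zero component, that it is nonresonant, and that all internal modes are radiating.

\textit{Step 1.} Let $\phi$ have $n$ nonzero components, one of which we make positive. These components and the corresponding $n\times n$ block of $B$ are determined by $n$ numbers $T_j$, by $n-1$ phase factors, and by $(n-1)^2$ entries of $C$, since the row and column sums of $C$ vanish. So this block and $\phi(0)$ are algebraic over $n^2$ numbers. If $\phi_j=0$ for some $j$, then $\sum_kB_{jk}\phi_k(0)=0$ is a relation for the remaining entries of $B$. The transcendence degree would then be less than $N^2$.

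Hence $n=N$. The same count shows that the $T_j$ and the entries of $C'=(C_{jk})_{j,k<N}$ are algebraically independent. We may therefore treat them as indeterminates, with $D\in\mathbb Q[\rho,T,C']$.

\textit{Step 2.} We claim that $D=D_0(\rho,T)D_1$ with $D_1$ irreducible. As $\rho\to\infty$ we have $a,b\sim(1\pm i)\rho/2$ and
\begin{equation}\label{large}
\lambda^{-2}\mathsf N=(aQ^2)^{-1}\oplus(bQ^2)^{-1}+O(\rho^{-2}).
\end{equation}
By \eqref{D}, the part of $D$ of top degree in $C'$ is $(\det C')^2$ times a function of $(\rho,T)$. Up to a nonzero factor, this function is the determinant of the compression of $\mathsf N^{-1}$ to $\mathbb C\mathbf 1\oplus\mathbb C\mathbf 1$. By \eqref{large}, it is not identically zero. Since $\det C'$ is irreducible, every factor of $D$ that involves $C'$ has top part divisible by $\det C'$, and so involves $C_{11}$.

Adding $\epsilon$ to the variable $C_{11}$ adds $\epsilon vv^t$ to $C$, where $v=e_1-e_N$. Thus $D$ has degree two in $C_{11}$. If there were two factors involving $C'$, both would be linear in $C_{11}$. Then for real $\rho,T$ and $C=\epsilon vv^t$, the roots of $D$ in $\epsilon$ would be real. But by \eqref{large} these roots are asymptotic to real multiples of $a$ and $b$. This proves the claim.

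Setting $C=0$ shows that $D_0$ divides $D_*$. At the points $a=-T_j$ and $b=-T_j$ of the conic $a^2+b^2=2$, the function $D_*$ has a simple zero. The quotient $D/D_*$ has a pole there, because its linear part in $C$ is $\lambda^{-2}\sum_jC_{jj}(k(a,b)+k(b,a))_{jj}$. So $D_0$ can vanish only where $\lambda=0$. We conclude that the roots $\rho_1,\rho_2,\dots$ of $D$ with $\lambda\neq0$ are simple and are conjugate over $\mathbb Q(T,C')$.

\textit{Step 3.} We replace $C$ by $\epsilon C$ and locate the zeros of $D$ on the conic as $\epsilon\to0$. By \eqref{large} they converge to zeros of $D_*$. Direct evaluation gives
\[
\mathsf N=0\quad\text{at }a=-b=\pm1,\qquad\mathsf N=\pm2\begin{pmatrix}\Id&-\Id\\-\Id&\Id\end{pmatrix}\quad\text{at }a=b=\pm1 .
\]
Thus, except at $a=b=\pm1$, the poles of $\lambda^{-2}\mathsf N$ are simple. By \eqref{D}, the zeros near these simple poles satisfy $\lambda=\mathrm{const}+O(\epsilon)$.

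At $a=b=\pm1$, the function $\lambda$ is a local coordinate and $D_*$ vanishes to order $2N$. With $\lambda=\sqrt\epsilon\,\varkappa$, formula \eqref{D} shows that $\epsilon^{-N}D$ converges to a nonzero multiple of
\[
\det\big(\varkappa^2\pm2(C+C^t)\big).
\]
Let $\mu_1,\dots,\mu_{N-1}$ be the eigenvalues of $-2(C+C^t)$ on $\mathbf 1^\perp$. This is a generic symmetric operator on $\mathbf 1^\perp$, so the $\mu_l$ are algebraically independent. The zeros near $a=b=1$ are $\lambda\sim\pm\sqrt{\epsilon\mu_l}$, and those near $a=b=-1$ are $\lambda\sim\pm i\sqrt{\epsilon\mu_l}$. In addition there are two zeros $\lambda=o(\sqrt\epsilon)$ near each point. Each pair $\pm\lambda$ corresponds to one value of $\rho$.

In particular, $D$ vanishes at $a=b=1$ to order at most two, for small $\epsilon$ and hence at our generic point. It does vanish there, by gauge invariance, and it is even in $\lambda$. This proves $(N1)$.

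\textit{Step 4.} For each root $\rho_l$ choose one of the two corresponding values $\lambda^{(l)}$. We claim that
\begin{equation}\label{indep}
\sum_ln_l\lambda^{(l)}\ \text{is transcendental over }\mathbb Q(T)\text{ for all rational }(n_l)\neq0 .
\end{equation}
Suppose not, and let $n_1\neq0$. The substitution $C\mapsto\epsilon C$ embeds $\mathbb Q(T,C')$ into the field of complex Puiseux series in $\epsilon$. By Step 2, we can extend this embedding to the algebraic closure so that $\rho_1$ goes to the root with $\lambda\sim\pm\sqrt{\epsilon\mu_1}$. The sum in \eqref{indep} goes to a constant. By Step 3, its coefficient of $\sqrt\epsilon$ is a combination of the $\sqrt{\mu_l}$ over $\mathbb Q(i)$, in which the coefficient of $\sqrt{\mu_1}$ has real part $\pm n_1$. Such a combination is not zero, and \eqref{indep} follows.

For $0<\lambda<1$ we have $d\rho/d\lambda\neq0$. So Step 2, Lemma \ref{det} and \eqref{indep} give $(N3)$. A bounded solution at the threshold would give a root with $\lambda=1$. An eigenvalue $\lambda>1$ would give two roots $\rho=a\pm b$ with the same $\lambda$. Both contradict \eqref{indep}, so $(N2)$ holds.

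\textit{Step 5.} We check condition $(a)$ of Proposition \ref{finite}. It is enough to do so for one choice of $T$ and $C$. Take real $T_j$ such that the $Q_j$ are not all equal. Take $C=\epsilon C_0$, where $C_0$ is the orthogonal projection onto $\mathbf 1^\perp$. Then
\[
\epsilon^{-1}\Pi(1)\to2C_0+(C_0Q^{-2}-Q^{-2}C_0)\quad\text{as }\epsilon\to0 .
\]
The second term is real and skew-symmetric, so a real null vector of the limit must be a multiple of $\mathbf 1$. But the limit maps $\mathbf 1$ to $C_0Q^{-2}\mathbf 1\neq0$. Hence $\det\Pi(1)\neq0$ for small $\epsilon\neq0$.

\textit{Step 6.} Suppose that an internal mode $(\lambda,\xi)$ is not radiating. By \eqref{indep}, the numbers $\lambda,T_1,\dots,T_N$ are algebraically independent. Proposition \ref{finite} applies, so \eqref{mass} holds. By Lemma \ref{infinity}, $m_j(\infty)+T_j$ is a rational function of $T_j$ alone, with coefficients algebraic over $\mathbb Q(\lambda)$. By \eqref{mass} and independence, each of these functions is constant.

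This is impossible in case $(i)$ of the lemma. In case $(ii)$ it means that the M\"obius map $T_j\mapsto\hat T_j$, which fixes $\pm1$, is a translation. Then $\kappa_j=1$, that is, $I=J=\{0\}$. As this holds on every edge, $\xi=0$, a contradiction.
\end{proof}

\subsection{Instability analysis for the repulsive $\delta'_s$ coupling}

Let $B_{jk}=1/\beta$ with $\beta>0$, and let $\omega>N^2/\beta^2$. Put $\alpha=N/(\beta\sqrt\omega)\in(0,1)$. The symmetric profile $\phi_\beta$ has all its components equal to $\sqrt\omega\sech(\sqrt\omega x-\tanh^{-1}\alpha)$.

\begin{theorem}\label{deltaprime}
Let $N\geq2$ and $\beta>0$.

$(i)$ If $\beta^2\omega/N^2\in(2,\frac{11}4]\cup[80,\infty)$, then $e^{i\omega t}\phi_\beta$ is spectrally stable.

$(ii)$ If $\beta^2\omega$ is transcendental, then every standing wave of frequency $\omega$ with positive profile, including $e^{i\omega t}\phi_\beta$, is orbitally unstable.
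\end{theorem}

\begin{proof}
We scale to $\omega=1$.

\textit{Step 1.} We compute the spectrum at $\phi_\beta$. Here $T=-\alpha$. The operator $\HH$ splits into half-line problems along $\mathbb C\mathbf 1\oplus\mathbf 1^\perp$. On $\mathbb C\mathbf 1$ we have $C=0$, and the determinant is $-\lambda^2Q^4(a-\alpha)(b-\alpha)$. Besides the double eigenvalue $0$, this gives the simple eigenvalues $\pm(1-\alpha^2)$.

On $\mathbf 1^\perp$ we get copies of the Neumann problem, for which $C=-\alpha Q^2$ and
\begin{equation}\label{neumann}
W=Q^2\begin{pmatrix}(a-\alpha)(2Q^2-a(a-\alpha))&Q^2(b-2\alpha)\\Q^2(a-2\alpha)&(b-\alpha)(2Q^2-b(b-\alpha))\end{pmatrix}.
\end{equation}
Expanding with $ab=\rho^2/2-1$ and $Q^2=1-\alpha^2$, we find
\[
\det W=\tfrac18Q^4\rho(\rho-2\alpha)D_2,\qquad D_2=\frac{\Theta(\rho)+\Theta(2\alpha)}{\rho+2\alpha},\qquad\Theta(x)=x(x^2-2)(x^2-4).
\]
The polynomial $\Theta$ is positive and unimodal on $(0,\sqrt2)$, and its values at $2/\sqrt{80}$ and $4/\sqrt{11}$ are below $1.73$. So in case $(i)$ we have $0<\Theta(2\alpha)<1.73$. Since $\Theta(-1)=-3$ and $\Theta(7/4)<-1.74$, the function $\Theta(\rho)+\Theta(2\alpha)$ alternates in sign at $\rho=-\infty,-2,-1,0,7/4,2$. Its five roots are therefore real and less than $2$. An eigenvalue outside the essential spectrum has $\re\rho>0$, so $0<\rho\leq2$ and $\lambda$ is real. This proves $(i)$.

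\textit{Step 2.} Let $\alpha$ be transcendental and $\alpha^2<1/2$. Following Remark \ref{sector}, we work in the space of functions with $v_2=\dots=v_N$. It contains the symmetric problem and one Neumann problem, in the direction $(N-1,-1,\dots,-1)$. The profile $\phi_\beta$ is not a local minimizer there, since rotating the phase of the first component lowers the energy.

We show that $\phi_\beta$ is nonresonant in this space. The top homogeneous part of the quartic $D_2$ is $(\rho^5+(2\alpha)^5)/(\rho+2\alpha)$, a cyclotomic form. Hence $D_2$ is irreducible over $\mathbb Q(\alpha)$. Its roots are simple and, since $\Theta(2\alpha)\neq0$, different from $2$ and $\sqrt2$. For $a\geq\sqrt2$ the first column of $W$ is nonzero in both half-line problems. By Lemma \ref{det}, $(N1)$ and $(N2)$ hold and the internal modes are simple.

Now treat $\epsilon=1-\alpha$ as an indeterminate. At $\epsilon=0$ the roots of $D_2$ are $0,\pm\sqrt2,2$, so all roots are power series in $\epsilon$. The last one is $2+2\epsilon+O(\epsilon^2)$. Hence $\lambda=\pm\rho\sqrt{1-\rho^2/4}$ has a nonzero $\sqrt\epsilon$ term for this root, and is a power series in $\epsilon$ for the other three. The roots are conjugate, so we may argue as in Step 4 of the previous proof. We find that the Neumann eigenvalues in $(0,1)$ are transcendental, and that no nontrivial rational combination of them lies in $\mathbb Q(\alpha)$. Since $1-\alpha^2$ is irrational, $(N3)$ holds.

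\textit{Step 3.} The symmetric mode $\xi=(f,g)$, which is given by $\tilde\Psi_\alpha$, has positive energy. Indeed, let $L_2=-\Delta_B+1-2\phi^2$. The eigenvalue equation gives $L_2(f-g)=-\lambda(f+g)\neq0$ and $\langle L\xi,\xi\rangle=\langle L_2(f-g),f-g\rangle$. On symmetric functions $L_2$ is a half-line operator with the positive null vector $\phi_\beta$, so it is nonnegative.

\textit{Step 4.} We show that every Neumann mode is radiating. Its half-line profile is $(f,g)=c\Psi_a+d\tilde\Psi_b$. The second column of \eqref{neumann} is nonzero, because at $b=2\alpha$ its lower entry is $2\alpha Q^2(1-2\alpha^2)$. Hence $c\neq0$. Next, $g(0)\neq0$. Otherwise $Q^2c=(b-\alpha)^2d$, and then $g'(0)=0$ becomes $(a-\alpha)(b-\alpha)(a+b)d=0$, which forces $c=0$.

Suppose that the mode is not radiating. At $x=0$ we have $e^s(r_1-r_2)=Ng(0)\zeta+O(\zeta^2)$ and $r_1+r_2\neq0$. So Proposition \ref{finite}-$(b)$ and Lemma \ref{infinity} apply. Since $c\neq0$, the set $I$ contains $0$ and $1$ on every edge.

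On an edge with $|I|\neq|J|$, the limit $m_j(\infty)$ either contains two of the $a_i$, or equals $a_i+1$ with $i\geq1$. Thus $m_j(\infty)>2>1-T_j$. On an edge with $|I|=|J|$,
\[
\kappa_j\frac{1+\alpha}{1-\alpha}<\Big(\frac{\sqrt2-1}{\sqrt2+1}\Big)^2\,\frac{\sqrt2+1}{\sqrt2-1}<1,
\]
so $\hat T_j>0$ and $q_j'r_j'$ has a nonzero limit.

For the $\delta'_s$ coupling, the product $q_j'r_j'$ at the vertex does not depend on $j$. Hence all edges fall in the same case of Lemma \ref{infinity}. In case $(i)$ we contradict \eqref{mass}. In case $(ii)$ the vertex condition gives
\[
\beta=\sum_jq_j/q_j'\longrightarrow-\sum_j1/\hat T_j<0,
\]
again a contradiction. By Theorem \ref{criterion}-$(i)$, $\phi_\beta$ is orbitally unstable.

\textit{Step 5.} The remaining positive profiles are spectrally unstable. Let $t_j=-T_j$. The vertex conditions say that $t_j>0$, that $t_j^2(1-t_j^2)$ does not depend on $j$, and that $\sum_j1/t_j=\beta$. Let $n$ be the number of edges with $t_j^2>1/2$. If $n=0$, then $\phi=\phi_\beta$ with $\alpha^2<1/2$, the value $1/2$ being excluded by transcendence. So let $n\geq1$.

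Put $L_1=-\Delta_B+1-6\phi^2$. The decaying solutions of $L_1y=0$ and $L_2y=0$ on the $j$th edge are $\phi_j'$ and $\phi_j$, and neither vanishes at $0$. Every $H^1$-function is the sum of such solutions and a function vanishing at the vertex, and this splitting is orthogonal for the quadratic form. Hence the Morse index equals the Dirichlet Morse index plus the Morse index of $B-\diag(y_j'(0)/y_j(0))$.

For $L_2$ the Dirichlet index is $0$ and the matrix has a kernel, so the Morse index is at most $N-1$. For $L_1$ the Dirichlet index is $N$, since each $\phi_j'$ has one zero. The matrix is $B-\Lambda$, with $\Lambda=\diag((2t_j^2-1)/t_j)$. It has a negative eigenvalue if $n\geq2$, because $B$ has rank one. If $n=1$, we may assume that $t_1=\dots=t_{N-1}<t_N$, and then $t_1^2+t_N^2=1$. In this case $\det(-\Lambda)<0$ and
\[
\frac{\det(B-\Lambda)}{\det(-\Lambda)}=1-\frac1\beta\sum_j\frac{t_j}{2t_j^2-1}=\frac{(N-1)t_N^2/t_1-t_1^2/t_N}{\beta(t_N^2-t_1^2)}>0,
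\]
so there is again a negative eigenvalue.

Thus the Morse index of $L_1$ exceeds that of $L_2$ by at least two, while $\ker L_2$ is spanned by $\phi$. In this situation Grillakis' theorem \cite[Theorem 1.2]{Gri} provides a positive eigenvalue of $i\HH$. As the flow is smooth, orbital instability follows exactly as in \cite[Section 5.1]{Gol}.
\end{proof}

\begin{remark}
As $\omega\to\infty$, one root of $D_2$ is $\rho=2-\alpha+O(\alpha^2)$, so one Neumann mode has $\lambda\sim2\sqrt\alpha$. Its first harmonic in the continuous spectrum has order comparable to $\omega^{1/4}$. Thus no computation of bounded order could replace Proposition \ref{finite} in the proof above.
\end{remark}

\end{document}
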